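\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{Teo}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{hypo}[proposition]{Hypothesis}
\newcommand{\e}{\varepsilon}
\newcommand{\ii}{{\rm i}}
\newcommand{\pa}{\partial}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Rc}{\mathcal R}
\newcommand{\jj}{\mathbf j}
\newcommand{\ta}{\mathtt a}

\begin{document}

\title[Almost global stability of AdS with Robin conditions]{Almost global stability of anti-de Sitter space for the spherically symmetric Einstein-Klein-Gordon equations with Robin boundary conditions}
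\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study spherically symmetric perturbations of four dimensional anti-de Sitter space, evolving by the Einstein-Klein-Gordon equations with conformal mass and a Robin condition at infinity. Let the Robin parameter lie in the linearly stable range, outside a set of Hausdorff dimension zero. We prove that, for any $M$, every smooth perturbation of size $\e\ll1$ in a sufficiently high norm remains of size $\e$ up to the time $\e^{-M}$. During this time no trapped sphere forms, and the energy of each normal mode is almost constant. This excludes gravitational collapse on the time scale $\e^{-2}$ of the turbulent instability, and on all longer polynomial scales.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Our subject is the lifespan of small perturbations of the anti-de Sitter spacetime (AdS) in dimension $3+1$. We consider the Einstein-Klein-Gordon system with cosmological constant $-3$ and conformal mass,
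\begin{equation}\label{EKG}\tag{EKG}
\left\{\begin{aligned}
&{\rm Ric}(g)-\tfrac12{\rm Scal}(g)\,g-3g=2\,d\phi\otimes d\phi-\big(g^{-1}(d\phi,d\phi)-2\phi^2\big)g,\\
&\Box_g\phi+2\phi=0 .
\end{aligned}\right.
\end{equation}
In spherical symmetry we write
\begin{equation}\label{metric}
g=\frac1{\cos^2x}\Big(-cn\,dt^2+\frac nc\,dx^2+\sin^2x\;g_{\mathbb S^2}\Big),\qquad \phi=\psi\cot x,\qquad 0\le x<\ell:=\frac\pi2,
\end{equation}
where $c,n>0$ and $\psi$ depend on $(t,x)$. Time is normalized by $n(t,\ell)=1$. AdS is the solution $c=n=1$, $\psi=0$. At conformal infinity we impose the Robin condition
\begin{equation}\label{Robin}
\psi_x(t,\ell)=b\,\psi(t,\ell),\qquad b\in\R .
\end{equation}
This condition is reflecting: the total mass is conserved and linear waves do not decay. AdS is linearly stable for $b<2/\pi$ and linearly unstable for $b>2/\pi$, see \cite{IW,BHM}.

\medskip
{\bf Historical introduction for \eqref{EKG}.}
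Dafermos and Holzegel conjectured in 2006 that AdS is nonlinearly unstable under reflecting boundary conditions. For a massless scalar field with the Dirichlet condition, Bizo\'n-Rostworowski \cite{BR} observed numerically that data of size $\e$ collapse to a black hole in a time of order $\e^{-2}$. Moschidis \cite{Mos} proved the instability for the Einstein-massless Vlasov system. For recent work on the underlying transfer of energy to high frequencies we quote Kehle-Moschidis \cite{KM} and Chatzikaleas-Smulevici \cite{CS}.

In \cite{BR} the collapse is attributed to the resonances of the linear spectrum. Dias-Horowitz-Marolf-Santos \cite{DHMS} argued that a spectrum which is only asymptotically resonant should give stability for smooth perturbations. Simulations in a cavity led Maliborski-Rostworowski \cite{MR} to support this view, whereas Okawa-Cardoso-Pani \cite{OCP} reported collapse at times $\e^{-2}$ for non-resonant spectra too.

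The Robin condition allows one to pose the question for AdS itself. The problem is locally well posed by Holzegel-Warnick \cite{HW}. For a complex field, Masachs-Way \cite{MW} found quasi-periodic solutions numerically and formulated the expectation that all small data are stable. Bizo\'n, Hunik-Kostyra and Maliborski \cite[Section 6]{BHM} asked whether AdS is nonlinearly stable for \eqref{EKG}, \eqref{Robin} with $b<2/\pi$, and reported that their simulations were inconclusive. We know of no previous theorem which, for \eqref{EKG} with a reflecting condition, controls all small perturbations of AdS beyond the time $\e^{-2}$ associated with a cubic nonlinearity.

\medskip
{\bf Historical introduction for normal forms.}
Lifespans $\e^{-M}$ with $M$ arbitrary are known for many Hamiltonian equations on compact manifolds without boundary. We quote Bambusi-Gr\'ebert \cite{BG}, Bernier-Faou-Gr\'ebert \cite{BFG} and Bambusi-Bernier-Gr\'ebert-Imekraz \cite{BBGI} for semi-linear equations, and Delort \cite{Del} and Berti-Delort \cite{BD} for quasi-linear equations on the circle. These works use the fast decay of the coefficients of a smooth solution on the linear modes. With a boundary this decay fails in general, because the compatibility conditions are nonlinear; for \eqref{EKG} a power-law tail is observed in \cite{MW}. In \cite{BG} the difficulty is removed by a parity assumption. Bernier-Gr\'ebert \cite{BeG} avoid it by working in the energy space, which is supercritical for \eqref{EKG}.

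\medskip
{\bf Statement of the main results.}
The unknown is $U=(\psi,p)$, where $p=\psi_t/c$. Regularity at the center means that $\psi$ and $p$ extend to smooth odd functions on $I:=[-\ell,\ell]$. We set
\[
\|U\|_k:=\|\psi\|_{C^{k+1}(I)}+\|p\|_{C^k(I)} .
\]
The constraints determine $c$ and $n$ from $U$, and \eqref{EKG} becomes an evolution equation $\pa_tU=X(U)$, see \eqref{system}. A smooth datum is \emph{compatible} if all the time derivatives $\pa_t^i\psi|_{t=0}$, $i\ge0$, computed from the equation, satisfy \eqref{Robin}. This is necessary for the solution to be smooth. It holds for all data which vanish near $x=\pm\ell$.

\begin{Teo}{\bf (Almost global stability).}\label{main}
There is a set $\mathcal E\subset(-\infty,2/\pi)$ of Hausdorff dimension zero such that the following holds for $b\in(-\infty,2/\pi)\setminus\mathcal E$. For any integers $M,k\ge1$ there are $s\in\mathbb N$ and $C,\e_0>0$ with this property. If $0<\e\le\e_0$ and $U_0$ is a compatible datum with $\|U_0\|_s\le\e$, then \eqref{EKG}, \eqref{metric}, \eqref{Robin} has a unique smooth solution on $|t|\le\e^{-M}$ with $U(0)=U_0$, and on this interval
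\begin{equation}\label{tesi}
\|U(t)\|_k\le C\e,\qquad \|c(t)-1\|_{C^{k+1}}+\|n(t)-1\|_{C^{k+1}}\le C\e^2 .
\end{equation}
In particular no sphere of symmetry in the region $|t|\le\e^{-M}$ is trapped.
\end{Teo}

The linear modes are $\sin(\omega_jx)$, $j\geq1$, see Section \ref{sec:small}. Let $\psi_j,p_j$ be the coefficients of $\psi,p$ on these modes, normalized in $L^2(0,\ell)$. The energy of the $j$-th mode is $\mathsf E_j(U):=\frac12(\omega_j^2\psi_j^2+p_j^2)$.

\begin{Teo}{\bf (Absence of energy cascade).}\label{main2}
In Theorem \ref{main} one may also require that
\[
\sum_{j\ge1}\big|\mathsf E_j(U(t))-\mathsf E_j(U_0)\big|\le\e^3,\qquad |t|\le\e^{-M}.
\]
\end{Teo}

{\bf Comments on the results.}
No condition is imposed on the distribution of the energy among the modes. For example, let $U_0=\e U_*$ with $U_*$ smooth and vanishing near the boundary. Then \eqref{tesi} holds for every $M$ and $k$ once $\e$ is small.

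The theorems answer the question of \cite{BHM} on all polynomial time scales. They do not give stability for infinite time. As in \cite{BFG,BBGI}, the norm which is controlled is weaker than the norm of the datum. Nothing is claimed for $b\in\mathcal E$, a set which contains the resonant Neumann value $b=0$.

\medskip
{\bf Ideas of the proof.}
The starting point is the method of Feola-Gr\'ebert-Iandoli \cite{FGI} for quasi-linear equations on tori, which builds on Delort \cite{Del09} and Ionescu-Pusateri \cite{IP}. One cuts the frequencies at a negative power $N$ of $\e$. Below $N$, small divisors may be estimated by the largest frequency, since this only costs powers of $N$. Above $N$, one uses the structure of the equation to gain a derivative. In \cite{FGI} this is done for one step of normal form. We do it to any order and in the presence of a boundary.

\textsc{The low modes.} The high modes of $U$ are not negligible, since the low modes force them through the boundary. We therefore write $U=\Psi(z)+w$. Here $z$ ranges over the first $N$ modes, and the polynomial $\Psi$ parametrizes an approximately invariant manifold which contains the forced tail. On this manifold the actions are almost conserved. We define them by averaging, as in the adiabatic theory of Kruskal \cite{Kru}. The initial smallness of $w$ is deduced from the regularity of the solution \emph{in time}.

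\textsc{Diagonalization.} We adapt the super-adiabatic projectors of Nenciu \cite{Nen} to separate the high positive frequencies from all the others. This shows that the total action of $w$, a weak norm, is almost conserved. The total action of the high modes plays a similar role in \cite{BFG,BBGI}.

\textsc{The gain of one derivative.} A cancellation at the center shows that the top derivatives are amplified only by the blue-shift along radial light rays. This blue-shift is a total derivative along the reflected rays, up to $O(\e^M)$. Hence, if $\|U\|_k$ is small, then $\|U\|_{k+1}$ grows at most linearly. Interpolation with the weak bound on $w$ closes the argument.

\section{Small divisors}\label{sec:small}
Let $b<2/\pi=1/\ell$. The linearized equation is $\psi_{tt}+\Lambda^2\psi=0$, where $\Lambda^2=-\pa_x^2$ acts on odd functions satisfying \eqref{Robin}. This operator is positive definite, because $\psi(\ell)^2\le\ell\int_0^\ell\psi_x^2$. Its eigenfunctions are $\sin(\omega x)$ with $\omega>0$ and $\omega\cot(\omega\ell)=b$.

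For $\vartheta\ge\pi$ consider the equation
\begin{equation}\label{quant}
\ell\omega+\frac\pi2+\arctan\frac b\omega=\vartheta,\qquad\omega>0 .
\end{equation}
The derivative in $\omega$ of the left hand side is $(\ell\omega^2+\beta)/(\omega^2+b^2)$, where $\beta:=\ell b^2-b$. For $b\le0$ the left hand side increases, starting below $\pi$. For $0<b<1/\ell$ it starts at $\pi$, decreases and then increases. Hence \eqref{quant} has exactly one root $\omega(b,\vartheta)$. This root is analytic, and $\xi(b,\vartheta):=(\ell\omega^2+\beta)^{-1}$ is positive and decreases to $0$ as $\vartheta\to\infty$. The frequencies are
\[
\omega_j=\omega(b,j\pi)\in(2j-2,2j),\qquad \omega_{-j}:=-\omega_j,\qquad j\ge1 .
\]
For a tuple $\jj=(j_1,\dots,j_d)$ of non-zero integers set $\Omega_\jj:=\omega_{j_1}+\dots+\omega_{j_d}$. We call $\jj$ \emph{paired} if each integer $j$ occurs in it as often as $-j$.

\begin{proposition}{\bf (Non-resonance conditions).}\label{NR}
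There is $\mathcal E\subset(-\infty,2/\pi)$ of Hausdorff dimension zero with the following property. If $b\notin\mathcal E$ and $d\ge1$, there are $\gamma,\tau>0$ such that
\[
{\rm dist}(\Omega_\jj,2\Z)\ge\gamma\,\big(\max_i|j_i|\big)^{-\tau}
\]
for every tuple $\jj$ of length at most $d$ which is not paired.
\end{proposition}

The proof has three steps. The use of the \L ojasiewicz inequality for small divisors goes back to Delort-Szeftel \cite{DS}.

\begin{proof}
{\bf Step 1: independence.} We claim that $\sum_{i=1}^d\kappa_i\omega(\cdot,\vartheta_i)$ is not constant if the $\vartheta_i\ge\pi$ are distinct and $\kappa\in\R^d\setminus\{0\}$. For $b=-1/\delta$ with $\delta>0$ small, equation \eqref{quant} reads
\[
\ell y+\delta\arctan y=\eta,\qquad y=\delta\omega,\quad\eta=\delta\vartheta .
\]
Its solution is analytic near $(\delta,\eta)=(0,0)$, odd in $\eta$, and equal to $\eta/\ell-(\delta/\ell)\arctan(\eta/\ell)+O(\delta^2)$. Therefore
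\[
\omega=\frac\vartheta\ell+\sum_{m\ge0}B_m(\delta)\,(\delta\vartheta)^{2m+1},\qquad B_m(0)\ne0\quad\text{for all } m .
\]
By the Vandermonde formula there is a least $m$ with $S_m:=\sum_i\kappa_i\vartheta_i^{2m+1}\ne0$. Then $\sum_i\kappa_i\omega(b,\vartheta_i)$ is a constant plus $B_m(0)S_m\delta^{2m+1}+O(\delta^{2m+2})$, which proves the claim.

\smallskip
{\bf Step 2: a quantitative bound.} Differentiating \eqref{quant} gives $\pa_b\omega=-\omega\xi$. It follows that $\xi$ and any constant multiple $a$ of $\pa_b\omega$ satisfy
\[
\pa_b\xi=-\xi^2(\beta'-2+2\beta\xi),\qquad\pa_ba=-a\xi(\beta'-1+2\beta\xi).
\]
Taking $d$ copies of these equations we obtain a polynomial vector field $V$ in the variables $(b,\xi_1,\dots,\xi_d,a_1,\dots,a_d)$. Set $F_l:=V^{l-1}(a_1+\dots+a_d)$ for $l\ge1$. By Hilbert's basis theorem the ideal generated by all the $F_l$ is generated by $F_1,\dots,F_L$ for some $L$.

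Fix a compact interval $B\subset(-\infty,2/\pi)$ and $C_0>0$, and put
\[
K:=\{b\in B,\ 0\le\xi_i\le\xi(b,\pi),\ |a_i|\le C_0\},\qquad\Delta:=\prod_ia_i\xi_i\prod_{i<i'}(\xi_i-\xi_{i'}).
\]
At a point of $K$ with $\Delta\ne0$ we can write $\xi_i=\xi(b,\vartheta_i)$ and $a_i=\kappa_i\pa_b\omega(b,\vartheta_i)$, with $\vartheta_i,\kappa$ as in Step 1. There $F_l=\pa_b^l\sum_i\kappa_i\omega(b,\vartheta_i)$. By analyticity $F_1,\dots,F_L$ do not all vanish at this point.

The \L ojasiewicz inequality \cite[Theorem 6.4]{BM} states the following: if $F,G$ are analytic near a compact semianalytic set $K$, and $G$ vanishes at the zeros of $F$ in $K$, then $|F|\gtrsim|G|^\alpha$ on $K$ for some $\alpha>0$. Thus $\sum_{l\le L}F_l^2\gtrsim|\Delta|^\alpha$ on $K$.

Now fix non-zero integers $\kappa_1,\dots,\kappa_d$. For $1\le j_1<\dots<j_d=j$ let $\Omega:=\sum_i\kappa_i\omega_{j_i}$. Uniformly on $B$ we have $|a_i|\sim j_i^{-1}$ and $\xi_i\sim j_i^{-2}$. Since $\pa_\vartheta\omega\gtrsim1$, we also have $|\xi_i-\xi_{i'}|\gtrsim j^{-4}$ for $i\neq i'$. Hence, for some $C_1$ independent of the indices,
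\begin{equation}\label{transv}
\max_{1\le l\le L}|\pa_b^l\Omega|\gtrsim j^{-C_1},\qquad\max_{1\le l\le L+1}|\pa_b^l\Omega|\lesssim1\qquad\text{on }B .
\end{equation}

\smallskip
{\bf Step 3: the exceptional set.} By \eqref{transv} we can split $B$ into $O(j^{C_1})$ intervals, on each of which $|\pa_b^l\Omega|\gtrsim j^{-C_1}$ for one $l\le L$. Let $\tau>C_1$ and $y\in\R$. On such an interval the set $\{|\Omega-y|\le j^{-\tau}\}$ has $O(1)$ components, by Rolle's theorem. Each has length $O(j^{-(\tau-C_1)/L})$, as one sees by taking an $l$-th finite difference. Moreover only $O(1)$ even integers $y$ are relevant.

So the $b\in B$ such that ${\rm dist}(\Omega,2\Z)\le j^{-\tau}$, for some indices with $j_d=j$, are covered by $O(j^{C_1+d})$ intervals of that length. The set of $b$ for which this happens for infinitely many $j$ has Hausdorff dimension at most $L(C_1+d+1)/(\tau-C_1)$. The intersection of these sets over $\tau$ has dimension zero. We add to it the set of $b$ for which some $\Omega$ lies in $2\Z$, which is countable by Step 1.

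Let $\mathcal E$ be the union of the resulting sets over $d$, $\kappa$ and a countable exhaustion by intervals $B$. After cancellations, each $\Omega_\jj$ with $\jj$ not paired is one of the sums $\Omega$, and tuples of bounded length give finitely many $\kappa$. The proposition follows.
\end{proof}

From now on $b\in(-\infty,2/\pi)\setminus\mathcal E$ is fixed.

\section{Functional setting}
Let $\Cc^k$ be the space of odd pairs $U\in C^{k+1}(I)\times C^k(I)$, with the norm $\|\cdot\|_k$. Let $\Y^k\subset\Cc^k$ be the subspace defined by the single condition \eqref{Robin}. We also use the Hilbert scale
\[
\Hc^a:=D(\Lambda^{a+1/2})\times D(\Lambda^{a-1/2}),\qquad|U|_a^2:=\|\Lambda^{a+1/2}\psi\|^2_{L^2(0,\ell)}+\|\Lambda^{a-1/2}p\|_{L^2(0,\ell)}^2 .
\]
Thus $\Hc^{1/2}$ consists of the odd pairs in $H^1\times L^2$, and $\Hc^{3/2}$ of the odd pairs in $H^2\times H^1$ which satisfy \eqref{Robin}. With $\A_0U:=(p,-\Lambda^2\psi)$ we have the continuous maps
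\begin{equation}\label{emb}
\Y^1\subset\Hc^{3/2}\subset\Cc^0\subset\Hc^{1/2},\qquad\A_0^{-1}:\Cc^k\to\Y^{k+1},\qquad\Hc^{k+3/2}\subset\Cc^k .
\end{equation}
The norm $|U|_0$ controls the norm of $L^2(I)\times H^{-1}(I)$. Sobolev interpolation and $H^{j+2/3}\subset C^j$ give $\|U\|_j\lesssim|U|_0^{\vartheta}\|U\|_k^{1-\vartheta}$ for $j<k$, with $\vartheta=(k-j-\frac23)/(k+1)$. In particular
\begin{equation}\label{interp}
\|U\|_1\lesssim|U|_0^{3/4}\|U\|_{10}^{1/4},\qquad\|U\|_k\lesssim|U|_0^{\vartheta_k}\|U\|_{k+1}^{1-\vartheta_k},\quad\vartheta_k:=\frac1{3(k+2)} .
\end{equation}

\noindent{\bf Symplectic structure.} The complexification of $\Hc^0$ has an orthonormal basis $(e_j)_{j\ne0}$ with $\A_0e_j=\ii\omega_je_j$ and $e_{-j}=\bar e_j$. The bilinear form
\[
\sigma(U,U'):=\int_0^\ell(\psi p'-p\psi')\,dx
\]
identifies $\Hc^{-a}$ with the dual of $\Hc^a$. One has $\ii\sigma(e_j,\bar e_{j'})={\rm sign}(j)\,\delta_{jj'}$.

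\smallskip
\noindent{\bf Classes of operators.} We denote by $\mathcal O^0$ the algebra of operators which are bounded on $\Hc^a$ for all $|a|<1$. We denote by $\mathcal O^1$ the space of operators which are bounded from $\Hc^a$ to $\Hc^{a-1}$ for all $0<a<1$. It contains $\A_0$ and $\mathcal O^0$, and it is stable under left and right multiplication by $\mathcal O^0$.

A bounded operator $B:\Hc^{3/2}\to\Hc^{1/2}$ is \emph{Hamiltonian} if it is real and
\begin{equation}\label{skew}
\sigma(BW,W')+\sigma(W,BW')=0 .
\end{equation}
By duality it extends to a bounded map $\Hc^{-1/2}\to\Hc^{-3/2}$. By interpolation it belongs to $\mathcal O^1$, with the same bound, and \eqref{skew} holds for $W,W'\in\Hc^{1/2}$.

\smallskip
\noindent{\bf Norms adapted to the center.} For a smooth function $\chi(t,x)$ we set, at a fixed time,
\[
[\chi]_k:=\max_{|\gamma|\le k}\|\pa_{t,x}^\gamma\chi\|_{L^\infty(I)},\qquad\{\chi\}_k:=[\chi\sin x]_k .
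\]
Since $\chi(x)=\frac x{\sin x}\int_0^1(\chi\sin)_x(\tau x)\,d\tau$, for $k\ge1$ we have
\begin{equation}\label{hardy}
\{\chi\}_k\sim[\chi]_{k-1}+\max_{|\gamma|=k}\|x\,\pa^\gamma\chi\|_{L^\infty}.
\end{equation}
By the Leibniz rule $\{\cdot\}_k$ is then an algebra norm for $k\ge1$, up to a constant, and
\begin{equation}\label{tame}
\{\chi_1\chi_2\}_k\lesssim\{\chi_1\}_k\{\chi_2\}_{k-1}+\{\chi_1\}_{k-1}\{\chi_2\}_k,\qquad k\ge2 .
\end{equation}
Finally consider the averaging operator
\[
\mathcal M\chi(x):=\frac1{\sin^3x}\int_0^x\chi(y)\sin^2y\,dy=\int_0^1\tau^2K(x,\tau)\chi(\tau x)\,d\tau .
\]
Its kernel $K$ is smooth, so \eqref{hardy} gives $\{\mathcal M\chi\}_k\lesssim\{\chi\}_k$.

\section{Hamiltonian formulation of the problem}
\subsection{Solution of the constraints}
Let $R=\tan x$ be the area radius, and set
\[
u:=\frac\psi{\sin x},\qquad v:=\frac p{\sin x},\qquad\Phi:=\phi_x^2+\frac{p^2}{R^2}=(u_x\cos x-u\sin x)^2+v^2\cos^2x .
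\]
For the metric \eqref{metric}, the system \eqref{EKG} is equivalent to $\psi_t=cp$ together with
\begin{align}
&n_x=\sin x\cos x\;\Phi n,\qquad(RR_xc)_x=nR_x(1+3R^2+2\psi^2),\label{constr}\\
&Rp_t=(cR^2\phi_x)_x+2nRR_x\psi,\label{wave}\\
&(c/n)_t=-2\sin x\cos x\;(c/n)\,\phi_x\phi_t .\label{mom}
\end{align}
This is system (4) of \cite{BHM}, whose unknowns are $A=c/n$, $e^{-\delta}=n$ and $f=u$.

Define the Misner-Sharp mass $m$ by $2m=RR_x(1-c/n)$. The second equation in \eqref{constr} becomes
\begin{equation}\label{mass}
(2nm)_x=n(R^2\Phi-2R_x\psi^2).
\end{equation}
A direct computation gives $R^2\Phi-2R_x\psi^2+(R\psi^2)_x=(u_x^2+u^2+v^2)\sin^2x$. Hence the renormalized mass $\mu:=n(2m+R\psi^2)$ satisfies $\mu_x=h\sin^2x$, with $h$ as below. The solution of \eqref{constr} which is regular at the center is therefore
\begin{equation}\label{coeff}
\begin{gathered}
n=\exp\Big(-\int_x^\ell\Phi\sin y\cos y\,dy\Big),\qquad h:=n(u_x^2+u^2+v^2+\psi^2\Phi),\qquad\varrho:=\mathcal Mh,\\
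\mu=\varrho\sin^3x,\qquad c=n+\cos^2x\,\big(n\psi^2-\varrho\sin^2x\cos x\big).
\end{gathered}
\end{equation}
Equation \eqref{wave} reads $p_t=(c\psi_x)_x-q\psi$ with $q:=(cR_x)_x/R-2nR_x$. This definition and \eqref{constr} give
\begin{equation}\label{q}
q=nu^2+\varrho\cos x,\qquad c_x=q\sin x\cos x+\Gamma,\qquad\Gamma:=2R(n-c).
\end{equation}
The functions $n,c,q$ are even, and $n=c=1$ at $x=\pm\ell$. We have obtained the system
\begin{equation}\label{system}
\pa_tU=X(U):=\big(cp,\ (c\psi_x)_x-q\psi\big)=:(p,\psi_{xx})+\Nc(U).
\end{equation}
On $\Y^1$ we have $X=\A_0+\Nc$.

\begin{lemma}\label{ham}
Let $H(U):=\frac12\mu(\ell)-\frac b2\psi(\ell)^2$. Then $dH(U)U'=\sigma(X(U),U')$ for $U,U'\in\Y^1$. Moreover every smooth solution of \eqref{system} satisfies \eqref{mom}.
\end{lemma}
\begin{proof}
Denote by a prime the variation in the direction $U'$. Write \eqref{mass} as $2m_x+2m\Phi\sin x\cos x=R^2\Phi-2R_x\psi^2$ and take its variation. Since $n(R^2-2m\sin x\cos x)=cR^2$, we get $(2nm')_x=cR^2\Phi'-4nR_x\psi\psi'$, that is
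\begin{equation}\label{var}
\big(nm'-cR^2\phi_x\phi'\big)_x=cp\,p'-\big((c\psi_x)_x-q\psi\big)\psi' .
\end{equation}
The quantity differentiated on the left vanishes at $x=0$, and it equals
\[
\tfrac n2(\mu/n)'-c\psi_x\psi'+\big((c-n)R+c/R\big)\psi\psi' .
\]
As $x\to\ell$ this tends to $\frac12\mu'(\ell)-b\psi(\ell)\psi'(\ell)$, because $c-n=O(\cos^2x)$. Integration gives the first claim. For $U'=\pa_tU$ the right hand side of \eqref{var} vanishes. Thus $nm_t=cR^2\phi_x\phi_t$, which is \eqref{mom}.
\end{proof}

Since $d^2H$ is symmetric, $dX(U)$ satisfies \eqref{skew} on $\Y^1$ for each $U\in\Y^1$.

\subsection{The transport equation}
Set $f:=\psi_x+p$. Its even and odd parts determine $U$, and $\|f\|_{C^k}\sim\|U\|_k$. The system \eqref{system} is equivalent to
\begin{equation}\label{transport}
f_t=cf_x+S,\qquad S:=c_xf-q\psi .
\end{equation}
In terms of $\alpha:=\psi(\ell)=\frac12\int_If$, the boundary condition and the equation at $x=\ell$ give
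\begin{equation}\label{bc}
f(\ell)+f(-\ell)=2b\alpha,\qquad\dot\alpha=\tfrac12\big(f(\ell)-f(-\ell)\big).
\end{equation}

\begin{lemma}\label{reg}
$(i)$ For $k\ge1$ the maps sending $U$ to $n,c\in C^{k+1}$, to $S\in C^k$ and to $\Nc(U)\in\Cc^{k-1}$ are analytic on $\Cc^k$, and all their differentials are bounded on bounded sets. At $U=0$, the maps $n-1$ and $c-1$ vanish to second order and $\Nc$ vanishes to third order. The map $\Nc:\Hc^{3/2}\to\Hc^{1/2}$ is also analytic.

$(ii)$ For smooth $f(t,x)$ and $k\ge2$,
\[
[c-1]_k+[c_x]_k+[S]_k\le C([f]_{k-1})\,[f]_k .
\]
The maps $f\mapsto c,S$ are Lipschitz for $[\,\cdot\,]_1$ on bounded sets.

$(iii)$ Let $k\ge2$ and let $U$ be smooth with $\|U\|_k\le1$. Then
\[
\|\pa_x^{k+1}S-c_x\,\pa_x^{k+1}f\|_{L^\infty}\le C_k .
\]
\end{lemma}
\begin{proof}
By \eqref{hardy} and $u_x\sin x=\psi_x-u\cos x$, we have $[u]_k+\{u_x\}_k+\{v\}_k\lesssim[f]_k$. Using \eqref{coeff} and \eqref{q} we bound in turn
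\[
\{\Phi\}_k,\qquad[n-1]_k+[n_x]_k,\qquad\{h\}_k,\qquad\{\varrho\}_k,\qquad\{q\}_k .
\]
Since $(\varrho\sin^2x)_x=(h-\varrho\cos x)\sin x$, each of the functions
\begin{equation}\label{better}
n\psi^2,\qquad\varrho\sin^2x,\qquad c,\qquad\Gamma,\qquad q\sin^2x
\end{equation}
is bounded in $[\,\cdot\,]_k$ together with its derivative in $x$. The bound on $S=c_xf-(q\sin x)u$ follows. Every operation used is a bounded multilinear map or an exponential. With \eqref{tame} this proves $(ii)$. For functions independent of $t$ it proves $(i)$ on $\Cc^k$.

If $U\in\Hc^{3/2}$, then $\psi_x,p\in C^{1/2}$. So $u$ is bounded and $|u_x|+|v|\lesssim|x|^{-1/2}$. The same operations show that $x\Phi$, $xh$, $x\varrho$ and $xq$ are bounded. Thus $c$ is Lipschitz and $q\psi$ is bounded, which completes $(i)$.

We prove $(iii)$. Set $\tilde q:=q\sin x$ and $\chi:=f\cos x-u$. By \eqref{q},
\[
S=\tilde q\chi+\Gamma f .
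\]
Both $\tilde q$ and $\chi$ are bounded in $C^k$ and vanish at $x=0$, so they are $O(|x|)$. Both $\tilde q\sin x$ and $u\sin x$ are bounded in $C^{k+1}$, see \eqref{better}. Hence $x\,\pa_x^{k+1}\tilde q$ and $x\,\pa_x^{k+1}u$ are bounded, and so are $\chi\,\pa_x^{k+1}\tilde q$ and $\tilde q\,\pa_x^{k+1}u$. Since $\Gamma$ is bounded in $C^{k+1}$, the Leibniz rule gives
\[
\pa_x^{k+1}S=(\tilde q\cos x+\Gamma)\,\pa_x^{k+1}f+O(1)=c_x\,\pa_x^{k+1}f+O(1).\qedhere
\]
\end{proof}

Define $X_0(U):=U$ and $X_{i+1}(U):=dX_i(U)X(U)$. A smooth solution satisfies $\pa_t^iU=X_i(U)$, and compatibility means that $X_i(U_0)\in\Y^1$ for all $i$. By Lemma \ref{reg}, $X_i$ maps $\Cc^k$ to $\Cc^{k-i}$ and is Lipschitz on bounded sets. So, along a smooth solution,
\begin{equation}\label{timeder}
[f]_k\lesssim_k\|U\|_k\qquad\text{whenever }\|U\|_k\le1 .
\end{equation}

\subsection{Local existence}
We give a proof in the gauge and the norms that we use.

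\begin{proposition}\label{local}
There are $\eta_0,t_0\in(0,1)$ such that every compatible $U_0$ with $\|U_0\|_4\le\eta_0$ generates a unique smooth solution of \eqref{system}, \eqref{Robin} on $[0,t_0]$. If moreover $\|U_0\|_k\le1$ for some $k\ge2$, then $[f]_k\le C_k\|U_0\|_k$ on $[0,t_0]$.
\end{proposition}
\begin{proof}
We iterate among the smooth functions $f$ on $[0,t_0]\times I$ whose Taylor series at $t=0$ is the one given by the $X_i(U_0)$. By Borel's lemma there is such a function with $[f]_2\lesssim\eta_0$. Indeed the Taylor polynomial of degree two satisfies this bound, and the remaining terms can be made arbitrarily small in $C^2$.

Given $f$ with $[f]_2$ small, compute $c$ and $S$ from it, so that $\frac12\le c\le2$. Let $(f^+,\alpha^+)$ solve the linear equation $f^+_t=cf^+_x+S$ with the conditions \eqref{bc} and the given initial values. The characteristics move to the left and need a time at least $\pi/2>t_0$ to cross $I$. Thus $f^+(-\ell)$ is determined by the initial datum. Then $\dot\alpha^+=b\alpha^+-f^+(-\ell)$ determines $\alpha^+$, and hence the inflow $f^+(\ell)$. By compatibility $f^+$ is smooth and has the prescribed Taylor series. For $k\ge2$ we claim that
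\begin{equation}\label{iter}
[f^+(t)]_k\le C\Big(\|U_0\|_k+\int_0^t\big([f]_k+[f^+]_k\big)\,dt'\Big),
\end{equation}
where $C$ depends on $k$ and on bounds for $\|U_0\|_k$, $[f]_{k-1}$ and $[f^+]_{k-1}$.

For $|\gamma|\le k$, Lemma \ref{reg}$(ii)$ bounds $(\pa_t-c\pa_x)\pa^\gamma f^+$ by the integrand. This gives the claim along the characteristics issued from $t=0$, and in particular at $x=-\ell$. By \eqref{bc} it holds for the time derivatives at $x=\ell$. The other derivatives at $x=\ell$ are recovered from $f_x^+=(f_t^+-S)/c$. The resulting errors are at most $C([f]_{k-1}+[f^+]_{k-1})$, which is bounded by the right hand side of \eqref{iter}. Integrating along the remaining characteristics proves the claim.

For small $\eta_0$ and $t_0$, \eqref{iter} with $k=2$ shows that a bound $[f]_2\le C'\eta_0$ is preserved by the iteration. By induction on $k$ and Gronwall's lemma, the iterates are bounded in every $C^k([0,t_0]\times I)$. For the difference of two iterates the same argument gives
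\[
[\delta f^+(t)]_1\le C\int_0^t\big([\delta f]_1+[\delta f^+]_1\big)\,dt' .
\]
Hence the iterates converge to a smooth solution of \eqref{transport}, \eqref{bc}. Uniqueness follows from the same inequality. Since $q\psi$ is odd, $\frac d{dt}\int_If=f(\ell)-f(-\ell)=2\dot\alpha$. So $\alpha=\psi(\ell)$ and \eqref{Robin} holds. The last assertion follows from \eqref{iter} with $f^+=f$, by induction on $k$.
\end{proof}

\section{An approximately invariant manifold}\label{sec:mfd}
In this section and the next we fix integers $k\ge10$ and $r\ge3$. The integer $N\ge1$ is a parameter. Let $\Pi$ be the spectral projector on the modes $|j|\le N$. Its real range is
\[
E:=\Big\{z=\sum_{0<|j|\le N}z_je_j\ :\ z_{-j}=\bar z_j\Big\},\qquad|z|:=|z|_{1/2}.
\]

\noindent{\bf Notation.} We write $A\prec B$ if $A\le CN^CB$, where $C$ depends only on $b,k,r$. For the norms which define $\mathcal O^0$ and $\mathcal O^1$ it may also depend on the index $a$; only finitely many indices are used in the end. By \eqref{emb}, $\|z\|_{k+1}\prec|z|$ on $E$.

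A polynomial $\sum_\jj F_\jj z_\jj$, where $z_\jj:=z_{j_1}\cdots z_{j_d}$, is \emph{admissible} if its degree is bounded in terms of $r$ and its coefficients have norm $\prec1$. We write $F=O_d$ if $\|F(z)\|\prec|z|^d$ for $|z|\le(CN^C)^{-1}$. For an admissible polynomial this means that it has no terms of degree less than $d$. We set $\D_0F:=dF(z)\A_0z$, so that $\D_0z_\jj=\ii\Omega_\jj z_\jj$. The torus $\mathbb T^N$ acts on $E$ by rotating $z_1,\dots,z_N$.

\begin{lemma}\label{mfd}
There are real admissible polynomials $\Psi:E\to\Y^{k+1}$ and $Z:E\to E$, with $\Psi(z)=z+O_3$ and $Z(z)=\A_0z+O_3$, such that $Z$ commutes with the action of $\mathbb T^N$ and
\begin{equation}\label{conj}
X(\Psi(z))-d\Psi(z)Z(z)=O_{r+1}\qquad\text{in }\Cc^k .
\end{equation}
\end{lemma}
\begin{proof}
We construct the homogeneous parts of degree $d=2,\dots,r$ by induction. In degree $d$, equation \eqref{conj} reads
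\[
(\D_0-\A_0)\Psi_d+Z_d=G_d .
\]
Here $G_d$ is the part of degree $d$ of $\Nc(\Psi)-d(\Psi-z)(Z-\A_0z)$. It involves only terms already constructed, and it is admissible with values in $\Cc^k$ by Lemma \ref{reg}. Note that $G_2=0$. For each monomial we must solve
\[
(\ii\Omega_\jj-\A_0)\Psi_\jj+Z_\jj=G_\jj .
\]
If there is $j$ such that $(\jj,-j)$ is paired, then $j$ is unique and $|j|\le N$. In this case $Z_\jj$ is the component of $G_\jj$ along $e_j$. Otherwise $Z_\jj=0$. This choice makes $Z$ commute with $\mathbb T^N$.

For all the other $j$ we have $|\omega_j|\prec|\Omega_\jj-\omega_j|$. For $|j|\le8rN$ this follows from Proposition \ref{NR}, and for $|j|>8rN$ from $|\Omega_\jj|\le2rN$. We divide the corresponding components of $G_\jj\in\Hc^{1/2}$ by $\ii(\Omega_\jj-\omega_j)$ and obtain $\Psi_\jj$ with $|\Psi_\jj|_{3/2}\prec1$. Using $k+1$ times the identity
\[
\Psi_\jj=\A_0^{-1}(\ii\Omega_\jj\Psi_\jj+Z_\jj-G_\jj)
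\]
and \eqref{emb}, we find that $\Psi_\jj\in\Y^{k+1}$ with norm $\prec1$. The construction commutes with complex conjugation, so $\Psi$ and $Z$ are real. Taylor's formula gives \eqref{conj}.
\end{proof}

We denote by $\D F:=dF(z)Z(z)$ the derivative along $Z$.

\begin{lemma}{\bf (Actions).}\label{actions}
For $1\le j\le N$ there is a real admissible polynomial $J_j=|z_j|^2+O_4$ such that $\D J_j=O_{r+2}$.
\end{lemma}
\begin{proof}
Let $\pa_j$ be the generator of the rotation of $z_j$, and let $\langle\cdot\rangle$ be the average over $\mathbb T^N$. Both commute with $\D$, and $\langle\pa_jF\rangle=0$ for all $F$. Set
\[
J_j:=\tfrac12\langle\sigma(\pa_j\Psi,\Psi)\rangle=|z_j|^2+O_4 .
\]
We integrate by parts on $\mathbb T^N$ and then use \eqref{conj} and Lemma \ref{ham}:
\begin{align*}
\D J_j&=\tfrac12\big\langle\sigma(\pa_j\D\Psi,\Psi)+\sigma(\pa_j\Psi,\D\Psi)\big\rangle=-\langle\sigma(\D\Psi,\pa_j\Psi)\rangle\\
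&=-\langle\pa_j(H\circ\Psi)\rangle+O_{r+2}=O_{r+2}.\qedhere
\end{align*}
\end{proof}

\section{Diagonalization}
\subsection{Separation of the high positive frequencies}
Let $\A(z)=\A_0+O_1$ be the Taylor polynomial of degree $r$ of $dX(\Psi(z))$. By Lemmas \ref{ham} and \ref{reg} it is admissible, with values in the Hamiltonian operators $\Hc^{3/2}\to\Hc^{1/2}$. In particular it is admissible with values in $\mathcal O^1$. On the complexified spaces, let $P_0$ be the projector on the $e_j$ with $j>N$, and let $P_0^\perp:=1-P_0$.

\begin{proposition}\label{proj}
There is an admissible polynomial $P(z)=P_0+O_1$ with values in $\mathcal O^0$ such that
\[
\D P-[\A,P]=O_{r+1}\ \text{ in }\mathcal O^1,\qquad P\,d\Psi=O_r\ \text{ in }\mathcal L(E,\Hc^{1/2}).
\]
\end{proposition}
\begin{proof}
{\bf Step 1: the algebraic induction.} Consider the derivations $\mathfrak L:=\D-[\A,\cdot\,]$ and $\mathfrak L_0:=\D_0-[\A_0,\cdot\,]$. Let $1\le d\le r$. Suppose that $P$ has been constructed up to degree $d-1$, and that $G:=P^2-P$ and $F:=\mathfrak LP$ are $O_d$. This is true for $d=1$ and $P=P_0$. Their parts $G_d$ and $F_d$ of degree $d$ are admissible in $\mathcal O^0$ and $\mathcal O^1$ respectively. From $[P,G]=0$ and $\mathfrak LG=FP+PF-F$ we obtain
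\[
[P_0,G_d]=0,\qquad\mathfrak L_0G_d=P_0F_dP_0-P_0^\perp F_dP_0^\perp .
\]
We add to $P$ the term $P_d:=(1-2P_0)G_d+B_d$, where $P_0B_dP_0=P_0^\perp B_dP_0^\perp=0$. The part of degree $d$ of $P^2-P$ becomes $G_d+P_0P_d+P_dP_0-P_d=0$. The part of degree $d$ of $\mathfrak LP$ vanishes if
\begin{equation}\label{syl}
\mathfrak L_0B_d=-P_0F_dP_0^\perp-P_0^\perp F_dP_0 .
\end{equation}

{\bf Step 2: solution of \eqref{syl} in $\mathcal O^0$.} Let $B$ and $F$ now denote the coefficients of a monomial $z_\jj$. We treat the block $P_0BP_0^\perp$; the other one is symmetric. Its matrix entries must be
\[
B_{jj'}=\frac{F_{jj'}}{\ii(\omega_j-\omega_{j'}-\Omega_\jj)},\qquad j>N\ge j' .
\]
The tuple $(\jj,-j,j')$ is not paired, since $j$ does not occur in it.

Let $\Delta_0$ be the projector on $|j|\le8rN$, and for $l\geq1$ let $\Delta_l$ be the projector on $2^{l-1}<|j|/(8rN)\le2^l$. In the operator norm of $\Hc^0$ we claim that
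\begin{equation}\label{block}
\|\Delta_lP_0BP_0^\perp\Delta_{l'}\|\prec2^{-\max(l,l')}\|\Delta_lF\Delta_{l'}\| .
\end{equation}
For $l=l'=0$ the matrix has size $\prec1$, and we apply Proposition \ref{NR} to each entry. In any other block all the entries satisfy
\[
\omega_j-\omega_{j'}-\Omega_\jj\ge2\max(|j|,|j'|)-6rN\ge2^{\max(l,l')} .
\]
With $\omega:=-\ii\A_0$, the block is then equal to
\[
-\ii\int_0^\infty e^{\tau\Omega_\jj}\,\big(e^{-\tau\omega}\Delta_lP_0\big)\,F\,\big(P_0^\perp\Delta_{l'}e^{\tau\omega}\big)\,d\tau .
\]
The integrand has norm at most $\exp(-\tau2^{\max(l,l')})\|\Delta_lF\Delta_{l'}\|$, and \eqref{block} follows.

Since $F\in\mathcal O^1$, we have $\|\Delta_lF\Delta_{l'}\|\prec2^{(1-a)l+al'}$ for every $0<a<1$. We take $a$ close to $1$ if $l\ge l'$, and close to $0$ otherwise. Then the right hand side of \eqref{block} is $\prec2^{-\gamma|l-l'|}$ for any given $\gamma<1$. Schur's test gives $B\in\mathcal O^0$, with norms $\prec1$. This completes the induction, so $\mathfrak LP=O_{r+1}$ and $P^2-P=O_{r+1}$.

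\smallskip
{\bf Step 3: the tangent space.} Differentiating the Taylor expansion of \eqref{conj} gives $\D(d\Psi)=\A\,d\Psi-d\Psi\,dZ+O_r$. Hence $Y:=P\,d\Psi$ satisfies
\[
\D Y-\A Y+Y\,dZ=O_r,\qquad PY-Y=O_{r+1}.
\]
Suppose that the lowest non-zero homogeneous part $Y_d$ of $Y$ has degree $d<r$. Then $P_0Y_d=Y_d$ and $\D_0Y_d-\A_0Y_d+Y_d\A_0=0$. A non-zero entry of $Y_d$ would give $\Omega_\jj-\omega_j+\omega_{j'}=0$ with $j>N\ge|j'|$. This contradicts Proposition \ref{NR}. Thus $Y=O_r$.
\end{proof}

\subsection{An invariant density for the light rays}
The next lemma replaces the reduction of the principal symbol to constant coefficients which is used on the circle, for instance in \cite{BD}. It is the only place where we need the distance of $\Omega_\jj$ from the non-zero even integers. We write $c[U]$ for the coefficient $c$ associated with $U$.

\begin{lemma}\label{weight}
There is a real admissible polynomial $\nu=1+O_1$ with values in $C^1(I)$ such that $\nu|_{x=\ell}=\nu|_{x=-\ell}$ and
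\[
\D\nu-\pa_x\big(c[\Psi(z)]\,\nu\big)=O_{r+1}\qquad\text{in }C^0(I).
\]
\end{lemma}
\begin{proof}
The Taylor coefficients $c_i$, $i\ge1$, of $c[\Psi(z)]$ vanish at $x=\pm\ell$. We construct $\nu_1,\dots,\nu_r$ with zero mean on $I$. In degree $d$ the equation is
\[
(\D_0-\pa_x)\nu_d=G_d:=\sum_{i=1}^d\pa_x(c_i\nu_{d-i})-\big((\D-\D_0)\nu\big)_d .
\]
The right hand side involves only terms of lower degree. It is admissible in $C^0$ and has zero mean. For each monomial we solve $\ii\Omega_\jj\nu_\jj-\pa_x\nu_\jj=G_\jj$ with $\nu_\jj(\ell)=\nu_\jj(-\ell)$.

If $\jj$ is paired, then $\Omega_\jj=0$, and we take for $-\nu_\jj$ the primitive of $G_\jj$ with zero mean. Otherwise the variation of constants formula gives a unique solution. Its only divisor is $\sin(\pi\Omega_\jj/2)$, so $\|\nu_\jj\|_{C^1}\prec1$ by Proposition \ref{NR}. Integrating the equation over $I$ shows that this solution has zero mean.
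\end{proof}

\section{Energy estimates}
It is enough to prove the theorems for $k\ge10$. Given $M$ and $k$ we choose, in this order,
\begin{equation}\label{param}
\ta:=3(k+2)(M+2),\qquad r:=6\ta,\qquad N:=\lceil\e^{-\theta}\rceil,\qquad L:=\lceil\ta/\theta\rceil,\qquad s:=L+1 .
\end{equation}
Here $\theta\in(0,1)$ is so small that each of the finitely many factors $CN^C$ below is at most $\e^{-1/10}$ for small $\e$. This is possible because their exponents depend only on $b,k,r$. Constants in $\lesssim$ may depend on $b,M,k$, but not on $\e$ or $T$. We always assume that $\e$ is small enough. In this section we work under the following assumption.

\begin{hypo}\label{hyp}
$U$ is a smooth solution of \eqref{system}, \eqref{Robin} on $[0,T]$, with $t_0\le T\le\e^{-M}$, and
\[
\|U(0)\|_s\le\e,\qquad\sup_{t\in[0,T]}\|U(t)\|_k\le\e^{1/2}.
\]
\end{hypo}

\subsection{Decomposition of the solution}
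On the ball $|z|\le\e^{1/3}$ the differential of $\Pi\Psi$ is within $\e^{1/2}$ of the identity. Hence there is a smooth curve $z(t)$ with $\Pi\Psi(z)=\Pi U$ and $|z|\le2|\Pi U|\lesssim\e^{1/2}$. We set
\[
w:=U-\Psi(z)\in\Y^{k+1},\qquad\zeta:=\dot z-Z(z).
\]
Then $\Pi w=0$, $\|\Psi(z)\|_{k+1}\le\e^{1/3}$ and $\|w\|_k\le1$. By \eqref{interp},
\begin{equation}\label{w1}
|w|_{1/2}\lesssim\|w\|_1\lesssim|w|_0^{3/4}.
\end{equation}
Taylor's formula for $\Nc:\Cc^1\to\Cc^0$ and \eqref{conj} give
\begin{equation}\label{eqw}
\dot w=\A(z)w-d\Psi(z)\zeta+\Rc,\qquad|\Rc|_{1/2}\prec\|w\|_1^2+|z|^{r+1}.
\end{equation}
We apply $\Pi$ to this equation. Since $\Pi\dot w=\Pi\A_0w=0$, we obtain
\begin{equation}\label{zeta}
|\zeta|\prec|z|\,|w|_{1/2}+|\Rc|_{1/2}.
\end{equation}

\begin{lemma}{\bf (Initial bounds).}\label{init}
One has $|z(0)|_{k+3/2}\lesssim\e$ and $|w(0)|_0\le\e^\ta$.
\end{lemma}
\begin{proof}
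We work on $[0,t_0]$. By Proposition \ref{local}, $\|\pa_t^iU\|_1\lesssim\e$ for $i\le L$. In particular $|z|\lesssim\e$. The identity
\[
\A_0^{k+1}\Pi U=\Pi\pa_t^{k+1}U-\sum_{i=0}^k\A_0^{k-i}\Pi\,\pa_t^i\big(\Nc(U)\big)
\]
gives $|\Pi U|_{k+3/2}\lesssim\e+N^k\e^3\lesssim\e$. Since $|z-\Pi U|_{k+3/2}\prec|z|^3$, the first bound follows.

The map $z'\mapsto\e^{-1}\Psi(\e z')$ differs from the inclusion $E\subset\Hc^{1/2}$ by a polynomial of bounded degree and of norm $\prec\e^2$. So this map, and the inverse of its projection on $E$, have derivatives of every order which are bounded on bounded sets, uniformly in $\e$. The chain rule gives $|\pa_t^iw|_{1/2}\lesssim\e$ for $i\le L$. Put $\lambda:=\sup_{[0,t_0]}|w|_{1/2}\lesssim\e$. Interpolation in time yields
\[
\sup_{[0,t_0]}|\dot w|_{1/2}\lesssim\lambda^{1-1/L}\e^{1/L}.
\]
We now solve \eqref{eqw} for $\A_0w$ and take the norm in $\Hc^{-1/2}$. Since $\Pi\dot w=0$, we have $|\dot w|_{-1/2}\le N^{-1}|\dot w|_{1/2}$. Using \eqref{w1} and \eqref{zeta} we get
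\[
\lambda\lesssim N^{-1}\lambda^{1-1/L}\e^{1/L}+\e^{-1/10}\big(\e\lambda+\lambda^{3/2}+\e^{r+1}\big).
\]
The terms with $\e\lambda$ and $\lambda^{3/2}$ are absorbed on the left. It follows that $\lambda\lesssim N^{-L}\e+\e^r\lesssim\e^{\ta+1}$, which gives the second bound.
\end{proof}

\subsection{Almost conserved quantities}
\begin{proposition}\label{low}
On $[0,T]$ one has
\[
|w|_0\le2\e^\ta,\qquad\|w\|_1+|\zeta|\le\e^{\ta/2},\qquad|z|+\|\Psi(z)\|_k\lesssim\e ,
\]
and, for $1\le j\le N$,
\begin{equation}\label{act}
\big||z_j(t)|^2-|z_j(0)|^2\big|\prec|z(t)|^4+|z(0)|^4+\e^4 .
\end{equation}
\end{proposition}
\begin{proof}
Let $y:=P(z)w$, and consider the real quantity $Q:=\ii\sigma(y,\bar y)$. Since $w$ is real and $\Pi w=0$, we have $\ii\sigma(P_0w,\overline{P_0w})=\frac12|w|_0^2$. Since $|(P-P_0)w|_0\prec|z||w|_0$, it follows that
\begin{equation}\label{equiv}
\tfrac25|w|_0^2\le Q\le\tfrac35|w|_0^2 .
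\end{equation}
By \eqref{eqw},
\[
\dot y-\A y=(\D P-[\A,P])w+(dP(z)\zeta)w-P\,d\Psi\,\zeta+P\Rc .
\]
Proposition \ref{proj} and \eqref{zeta} then give
\[
|\dot y-\A y|_{-1/2}\prec\|w\|_1^2+|z|^r,\qquad|y|_{1/2}\prec\|w\|_1 .
\]
The operator $\A(z)$ is Hamiltonian, so the term $\A y$ does not contribute to $\dot Q$. Therefore $|\dot Q|\prec\|w\|_1^3+|z|^r$. By \eqref{w1} and $r=6\ta$,
\[
|\dot Q|\lesssim\e^{-1/10}\big(|w|_0^{9/4}+\e^{3\ta}\big).
\]
As long as $|w|_0\le2\e^\ta$, Lemma \ref{init} and $\ta\ge4(M+2)$ give
\[
Q(t)\le\tfrac35\e^{2\ta}+C\e^{9\ta/4-M-1/10}\le\e^{2\ta}.
\]
By \eqref{equiv} this implies $|w|_0<2\e^\ta$. By continuity the first bound holds on $[0,T]$. The second follows from \eqref{w1} and \eqref{zeta}.

By Lemma \ref{actions}, $|\frac d{dt}J_j(z)|\prec|z|^{r+2}+|\zeta|\le2\e^{\ta/2}$. Integrating in time gives \eqref{act}. We multiply \eqref{act} by $2\omega_j^{2k+3}$, sum over $j$ and use Lemma \ref{init}:
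\[
|z(t)|^2_{k+3/2}\lesssim\e^2+\e^{-1/10}|z(t)|^4 .
\]
The last term is absorbed, because $|z|^2\lesssim\e$. Thus $|z|_{k+3/2}\lesssim\e$. By \eqref{emb} and $\Psi(z)=z+O_3$ we obtain $\|\Psi(z)\|_k\lesssim\e$.
\end{proof}

\subsection{The highest derivative}
\begin{proposition}\label{high}
On $[0,T]$ one has $\|U(t)\|_{k+1}\lesssim1+t$.
\end{proposition}
\begin{proof}
Let $F:=\pa_x^{k+1}f$. We differentiate \eqref{transport} $k+1$ times in $x$. The coefficient $c$ is bounded in $C^{k+1}$, so Lemma \ref{reg}$(iii)$ gives
\begin{equation}\label{top}
(\pa_t-c\pa_x)F=(k+2)c_xF+O(1).
\end{equation}
Next we look at the boundary. By \eqref{timeder} and Lemma \ref{reg}$(ii)$, the quantities $[f]_k$, $[c]_k$ and $[S]_k$ are bounded. Hence \eqref{transport} gives $\pa_t^{i+1}\pa_x^jf=c\,\pa_t^i\pa_x^{j+1}f+O(1)$ for $i+j=k$. Since $c(\pm\ell)=1$, it follows that $F=\pa_t^{k+1}f+O(1)$ at $x=\pm\ell$. We differentiate the first relation in \eqref{bc} $k+1$ times and use the second one:
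\begin{equation}\label{refl}
F(t,\ell)+F(t,-\ell)=O(1).
\end{equation}

Let $\tilde\nu(t,\cdot):=\nu(z(t))$, with $\nu$ given by Lemma \ref{weight}. Then $\frac12\le\tilde\nu\le2$ and
\[
(\pa_t-c\pa_x)\tilde\nu-c_x\tilde\nu=\big(\D\nu-\pa_x(c[\Psi(z)]\nu)\big)+d\nu(z)\zeta-\pa_x\big((c[U]-c[\Psi(z)])\nu\big).
\]
In $L^\infty$ the right hand side is $\prec|z|^{r+1}+|\zeta|+\|w\|_1$. By Proposition \ref{low} it is at most $\e^M$. Set $W:=\tilde\nu^{-k-2}F$. Since $\tilde\nu$ takes the same value at the two ends of $I$, \eqref{top} and \eqref{refl} become
\[
|(\pa_t-c\pa_x)W|\le C\e^M|W|+C,\qquad|W(t,\ell)|\le|W(t,-\ell)|+C .
\]
We follow the characteristic through $(t,x)$ backward in time, and restart it at $-\ell$ whenever it reaches $\ell$. A full crossing takes a time at least $\pi/2$, so there are at most $1+t$ restarts. Gronwall's lemma gives $|W(t,x)|\lesssim(1+t)e^{C\e^Mt}\lesssim1+t$.
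\end{proof}

\section{Proof of the main results}
\noindent{\bf Proof of Theorem \ref{main}.} We take $\mathcal E$ from Proposition \ref{NR} and $s$ from \eqref{param}. The theorem is a consequence of the next lemma.

\begin{lemma}{\bf (Main bootstrap).}\label{boot}
Under Hypothesis \ref{hyp} one has $\|U(t)\|_k\le C\e$ on $[0,T]$, with $C$ independent of $\e$ and $T$.
\end{lemma}
\begin{proof}
By Proposition \ref{high}, $\|w\|_{k+1}\le\|U\|_{k+1}+1\lesssim\e^{-M}$. By Proposition \ref{low}, $|w|_0\le2\e^\ta$. Since $\ta\vartheta_k=M+2$, the second inequality in \eqref{interp} gives
\[
\|w\|_k\lesssim\e^{M+2}\e^{-M}=\e^2 .
\]
Therefore $\|U\|_k\le\|\Psi(z)\|_k+\|w\|_k\lesssim\e$.
\end{proof}

By Proposition \ref{local}, Hypothesis \ref{hyp} holds with $T=t_0$. If it holds up to a time $T$, then $\|U(T)\|_k\le C\e$ by Lemma \ref{boot}. The state $U(T)$ is compatible. So Proposition \ref{local} extends the solution smoothly to $[T,T+t_0]$, where $\|U\|_k\lesssim\e$, and hence $\|U\|_k\le\e^{1/2}$. After finitely many steps we reach $T=\e^{-M}$. Negative times follow from the symmetry $(t,\psi,p)\mapsto(-t,\psi,-p)$.

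The bounds on $c$ and $n$ in \eqref{tesi} follow from Lemma \ref{reg}$(i)$. By Lemma \ref{ham} the metric \eqref{metric} solves \eqref{EKG}, and by \eqref{coeff} it is smooth at the center. Finally $g^{-1}(dR,dR)=c/(n\cos^2x)>0$, so no sphere of symmetry is trapped.\qed

\medskip
\noindent{\bf Proof of Theorem \ref{main2}.} One has $\sum_j\mathsf E_j(U)=\frac12|U|_{1/2}^2$. For $z\in E$ one has $\mathsf E_j(z)=\omega_j|z_j|^2$ if $j\le N$, and $\mathsf E_j(z)=0$ if $j>N$. By Proposition \ref{low},
\[
|U-z|_{1/2}\le|\Psi(z)-z|_{1/2}+|w|_{1/2}\lesssim\e^{3-1/10}.
\]
The Cauchy-Schwarz inequality gives $\sum_j|\mathsf E_j(U)-\mathsf E_j(z)|\lesssim\e^{4-1/10}$ at each time. By \eqref{act} also $\sum_j|\mathsf E_j(z(t))-\mathsf E_j(z(0))|\lesssim\e^{4-1/10}$. For small $\e$ the sum of these errors is at most $\e^3$.\qed

\end{document}
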